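\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\p}{\partial}
\newcommand{\ph}{\varphi}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}
\numberwithin{equation}{section}

\title{\bf Virasoro symmetry of irreducible unitary\\ representations of affine $SL(2,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At every real level we construct irreducible unitary representations of the centrally extended loop group of $\widetilde{SL}(2,\R)$ on which the diffeomorphism group of the circle acts projectively, implementing reparametrizations of loops. This gives a counterpart of the Segal--Sugawara action without positive energy. At a fixed nonzero level the Virasoro central charge takes a continuum of values. The construction uses a measure on loops in the projective line whose local amplitude is the exponential of a log-correlated field. This measure is quasi-invariant under both groups and ergodic under the loop group alone.
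\end{abstract}

\section{Introduction}
Two properties make the positive energy representations of a compact loop group useful in conformal field theory. They are unitary, and the group $\Diff$ of orientation preserving diffeomorphisms of the circle acts on each of them, implementing reparametrizations of loops \cite{segal,gw}. The loop group of $SL(2,\R)$ has no nontrivial unitary representations of positive energy \cite{jn}. The Segal--Sugawara construction, which supplies the second property, is therefore not available for it.

Zeitlin \cite{z1} approached the noncompact case through the loop $ax+b$ group, which he represented unitarily on Wiener space. He asked for a structure like a vertex algebra behind these representations, and for a fusion product. Frenkel and Zeitlin \cite{fz} then built modules over $\widehat{sl}(2,\R)$ by renormalizing correlation functions, leaving their unitarity open. They conjectured that a continuous series for $\widehat{sl}(2,\R)$ forms a braided tensor category (see also \cite{z2}). The usual constructions of vertex operators and fusion use changes of the coordinate on the circle. Wiener measure does not allow such changes, because the quadratic variation of a path records its parametrization. So a basic question comes first: can an irreducible unitary representation of affine $SL(2,\R)$ at nonzero level have conformal symmetry?

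In this article we show that it can. Let $G$ be the universal cover of $SL(2,\R)$ and let $LG$ be its group of smooth loops. For all $k\in\R$, $s\ge2$ and $\epsilon\in\R$ we construct strongly continuous families of unitary operators $U(g)$, $g\in LG$, and $V(f)$, $f\in\Diff$, such that
\begin{align}
U(g)U(h)&=e^{ikc(g,h)}U(gh),\label{r1}\\
V(f)U(g)V(f)^{-1}&=U(g\circ f^{-1}),\label{r2}\\
V(f_1)V(f_2)&=e^{-iks^2B(f_1,f_2)}V(f_1\circ f_2).\label{r3}
\end{align}
Here $c$ is a Kac--Moody cocycle and $B(f_1,f_2)=\int\log(f_1'\circ f_2)\,d\log f_2'$ is the Bott cocycle. Our main result (Theorems 4.1 and 5.1) is that {\it these relations hold with $U$ irreducible}. Thus $V$ is determined by $U$ up to scalars and lies in the von Neumann algebra generated by the loop group. Different values of $s$ give inequivalent representations. By \eqref{r3}, and in contrast with the Sugawara formula, the level does not determine the Virasoro central charge.

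The construction is based on a random loop $\gamma$ in the projective line which is a superposition of bumps. The bump of width $y$ at the point $x$ has size $y^se^{\ph(x,y)}$, where $\ph(x,y)$ is a log-correlated field $\ph$ averaged over that bump. A M\"obius transformation multiplies a small bump by its derivative, and a reparametrization $f$ multiplies $y$ by $f'(x)$. Both effects can be compensated by adding a function to $\ph$, and the law of $\ph$ is quasi-invariant under such shifts and under $\Diff$.

Let us compare this with other constructions. The multiplicative integral of Vershik, Gelfand and Graev \cite{vgg} gives irreducible representations at level zero, which depend on a measure on the circle. One can force $\Diff$ to act by integrating a representation over Shavgulidze's measure on diffeomorphisms \cite{shav}, but the result is a direct integral under the loop group. Baverez \cite{bav} constructs unitarizing measures for Kac--Moody algebras attached to compact groups and their complexifications. Neri and Varrin \cite{nv} study induced representations of the semidirect product of $\Diff$ with loops in $SL(2,\R)$, as a corner symmetry group of three-dimensional gravity. We know of no earlier irreducible unitary representation of $LG$ at nonzero level satisfying \eqref{r2}.

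Several ingredients come from elsewhere. The phase $\exp(ik\int\alpha\,d\ph)$ is the one used in \cite{z1}. Sums of bumps with lognormal amplitudes are the random wavelet cascades of \cite{abm}, and the transformation law of $\ph$ is that of the Liouville field \cite{ds}. The telescoping argument in Section 3 is Meyer's proof of Bony's paralinearization \cite{meyer}. Proving irreducibility by finding multiplication operators in the algebra of the group is the method of \cite{ggv,z1}. Recovering a Gaussian field from averaged logarithms of local sizes is an idea from \cite{bss}.

The paper is organized as follows. Section 2 recalls facts about Gaussian measures. In Section 3 we construct the measure and prove its quasi-invariance. Section 4 defines $U$ and $V$, and Section 5 proves irreducibility. Section 6 describes what is not proved here, including the tensor category conjecture.

\section{Gaussian measures and the log-correlated field: a reminder}
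{\bf Notation.} We write $\T=\R/2\pi\mathbb{Z}$ and $\la a,b\ra=\int_\T ab\,dt$, also when one factor is a distribution. Functions on $\T$ are real, $H^r$ is the Sobolev space, and $\p=d/dt$. Inner products in complex Hilbert spaces are written $(\cdot,\cdot)$ and are antilinear in the first argument. We fix $s\ge2$ and $\delta=1/20$. The constant in $\lesssim$ or $O(\cdot)$ may depend on the sample point, on fixed smooth data and on the order of a derivative. It never depends on the position or the scale.

\st{2.1. Gaussian measures.} We use the following theorems on centered Gaussian measures \cite{bog}.

{\it Cameron--Martin.} The shift by a vector $a$ of the Cameron--Martin space has density $\exp(\hat a-\frac12\|a\|^2)$, where $\hat a$ is the Gaussian variable associated with $a$. As $a$ runs over a dense subspace, these densities span a dense subspace of $L^2$. A function invariant under a dense set of such shifts is constant a.e.

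{\it Feldman--H\'ajek.} Two measures are equivalent if and only if they have the same Cameron--Martin space and the difference of the two squared norms is the quadratic form of a Hilbert--Schmidt operator.

Let $\Pi=\T\times(0,1]$, with points $z=(x,y)$ and area element $dz=y^{-2}dx\,dy$. We cut it into layers $\Pi_n=\{2^{-n-1}<y\le2^{-n}\}$, $n\ge0$. Let $W$ be white noise on $(\Pi,dz)$. We consider increasing $\sigma$-algebras $\F_n$ such that $W|_{\Pi_n}$ is $\F_{n+1}$-measurable and independent of $\F_n$. A random function of $z$ is {\it predictable} if its restriction to $\Pi_n$ is $\F_n$-measurable for each $n$. A sequence $r_n$ is {\it adapted} if $r_n$ is $\F_{n+1}$-measurable. We need the following form of Girsanov's theorem, which also holds for a pair of independent noises.

\st{Proposition 2.1.} {\it If $h$ is predictable and $\int h^2dz<\infty$ a.s., then, conditionally on $\F_0$, the law of $W+h$ is absolutely continuous with respect to that of $W$.}

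\st{Proof.} If $\int h^2dz$ is bounded, apply the Cameron--Martin formula to one layer after another. In general, replace $h$ by zero from the first layer on which the accumulated integral would exceed $L$. The new function is predictable, and it equals $h$ with probability tending to $1$ as $L\to\infty$.\qed

\st{2.2. The log-correlated field.} For $\beta>0$ let $\nu$ be the law of
\[
\ph(t)=\beta\sum_{p\in\mathbb{Z}}(1+|p|)^{-1/2}\,\mathsf{n}_p\,e^{ipt},
\]
where the $\mathsf n_p$ are standard Gaussian variables, complex for $p\ne0$, independent apart from the relation $\mathsf n_{-p}=\overline{\mathsf n_p}$. Its Cameron--Martin space is $H^{1/2}$. Fix an even smooth function $\psi\ge0$ supported in $[-1,1]$ with $\int\psi=1$, and set
\[
\psi_z(t)=\psi\big((t-x)/y\big),\qquad \ph(z)=y^{-1}\la\ph,\psi_z\ra .
\]
Part i) of the next statement is well known (see \cite{segal,ner}).

\st{Proposition 2.2.} {\it i) The measure $\nu$ is quasi-invariant under $\ph\mapsto\ph\circ f$ for $f\in\Diff$.\\
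ii) If $\beta$ is small enough, then for $\nu$-a.e.\ $\ph$ there is a constant $L$ such that
\begin{equation}\label{g1}
|\ph(z)|\le\delta\log(1/y)+L\qquad(z\in\Pi),
\end{equation}
and every smooth $e$ supported in an interval of length $O(y)$ satisfies
\begin{equation}\label{g2}
|\la\ph,e\ra|\lesssim y^{1-\delta}\big(\|e\|_\infty+y\|\p e\|_\infty\big).
\end{equation}
iii) If $\beta$ is small enough and $|x-x'|\le3\max(y,y')$, then}
\begin{equation}\label{g3}
\E\,e^{2\ph(z')-2\ph(z)}\lesssim\max(y/y',y'/y).
\end{equation}

\noindent{\bf Proof.} i) The squared Cameron--Martin norm of $b$ is a linear combination of $\int b^2$ and
\[
\iint\frac{(b(t)-b(u))^2}{\sin^2((t-u)/2)}\,dt\,du .
\]
A change of variables alters the last kernel by a bounded function. Hence the squared norm changes by a form that is bounded on $L^2$. Relative to $H^{1/2}$ this form is Hilbert--Schmidt, because $\sum_p(1+|p|)^{-2}<\infty$. Now apply the Feldman--H\'ajek theorem.

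ii) Put $q=2/\delta$. The stationary Gaussian function $(1-\p^2)^{-\delta/4}\ph$ lies in $L^q$ a.s. By interpolation, the norm of $e$ in the dual space $W^{\delta/2,q'}$ is bounded by the right side of \eqref{g2}. This proves \eqref{g2}, and it follows that the gradient of $\ph(z)$ is $O(y^{-1-\delta})$. It therefore suffices to check \eqref{g1} on a grid of mesh $4^{-n}$ in $\Pi_n$. The grid has $O(8^n)$ points, and $\ph(z)$ has variance $O(\beta^2(n+1))$ there. For small $\beta$ the Gaussian tail bound and the Borel--Cantelli lemma give \eqref{g1}.

iii) Split the Fourier series at $|p|=1/y$ and $|p|=1/y'$. This shows that $\ph(z')-\ph(z)$ has variance $O(\beta^2(1+|\log(y/y')|))$.\qed

We fix such a $\beta$ from now on. It does not depend on $s$. We call $\ph$ {\it good} if it satisfies \eqref{g1} and \eqref{g2}. Adding a bounded function preserves this property.

\section{A conformally quasi-invariant measure on loops}
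{\bf 3.1. Absorbing small errors.} We say that a sequence $r_n$, $n\ge0$, of smooth random functions on $\T$ has {\it order} $a$ if, almost surely,
\[
\|\p^jr_n\|_\infty\lesssim2^{-n(a-j)}\qquad\text{for every }j\ge0 .
\]

\noindent{\bf Lemma 3.1.} {\it Let $e_z$ be a predictable family of smooth functions supported in $|t-x|\le Cy$, with $C$ nonrandom. Suppose that $\|\p^je_z\|_\infty\lesssim y^{a-j}$ for all $j$. Then $r_n=\int_{\Pi_n}e_z\,W(dz)$ is adapted and has order $a-\delta$.}

\st{Proof.} Fix $j$. Let $K_n$ be the supremum of $1+y^{i-a}\|\p^ie_z\|_\infty$ over $z\in\Pi_n$ and $i\le j+1$. It is $\F_n$-measurable, and $\sup_nK_n<\infty$ a.s. For each $t$, the set of $z\in\Pi_n$ with $|t-x|\le Cy$ has bounded area. So, given $\F_n$, the variable $2^{n(a-i)}K_n^{-1}\p^ir_n(t)$ is Gaussian with bounded variance. With $q=2/\delta$, the Borel--Cantelli lemma gives $2^{n(a-i)}\|\p^ir_n\|_{L^q}\lesssim2^{n\delta/2}$. Now apply the inequality $\|u\|_\infty\lesssim2^{n/q}(\|u\|_{L^q}+2^{-n}\|\p u\|_{L^q})$ to $u=\p^jr_n$.\qed

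The next lemma says that an error made in one layer can be produced by a drift in later layers.

\st{Lemma 3.2.} {\it Let $a>0$, let $\sigma(z)\gtrsim y^{a+\delta}$ be predictable, and let $r_n$ be adapted of order $a+3/4$. There is a predictable $h$ with $\int h^2dz<\infty$ a.s.\ such that the functions $d_n=\int_{\Pi_n}\sigma(z)\psi_z\,h(z)\,dz$ satisfy}
\[
\sum_nd_n=\sum_nr_n,\qquad\|d_n\|_\infty\lesssim2^{-n(a+1/4)} .
\]

\noindent{\bf Proof.} Let $P_n$ be the projection onto frequencies $|p|\le2^n$, and let $\rho_n=\sum_{i<n}r_i$. Put $d_0=0$ and
\[
d_n=P_n\rho_n-P_{n-1}\rho_{n-1}=P_nr_{n-1}+(P_n-P_{n-1})\rho_{n-1}.
\]
Then $d_n$ is $\F_n$-measurable and $\sum d_n=\sum r_n$. Taking $j>a+1$, we get
\[
\|d_n\|_{L^2}\lesssim2^{-n(a+3/4)}+2^{-nj}\sum_{i<n}2^{i(j-a-3/4)}\lesssim2^{-n(a+3/4)} .
\]
Since $d_n=P_nd_n$, the bound on $\|d_n\|_\infty$ follows.

The operator $b\mapsto\int_{\Pi_n}b(x)\psi_z\,dz$ is the Fourier multiplier
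\[
\int_{2^{-n-1}}^{2^{-n}}\hat\psi(py)\,\frac{dy}{y},\qquad\hat\psi(u)=\int\psi(r)\cos(ur)\,dr .
\]
For $|p|\le2^n$ it is at least $\log2\cdot\cos1$. So $d_n$ is the image of an $\F_n$-measurable $b_n$ with $\|b_n\|_{L^2}\lesssim\|d_n\|_{L^2}$. Set $h(z)=b_n(x)/\sigma(z)$ on $\Pi_n$. Then
\[
\int_{\Pi_n}h^2dz\lesssim2^n\,2^{2n(a+\delta)}\,2^{-2n(a+3/4)}=2^{-n(1/2-2\delta)},
\]
which is summable.\qed

Combining this with Proposition 2.1 we obtain the following.

\st{Corollary 3.1.} {\it Let $\sigma$ be nonrandom, with $y^{s+\delta}\lesssim\sigma\lesssim y^{s-\delta}$, and let $r_n$ be adapted of order $s+3/4$. Then the law of $\int\sigma\psi_z\,W(dz)+\sum r_n$ is absolutely continuous with respect to the law of $\int\sigma\psi_z\,W(dz)$.}

\st{3.2. The measure.} For good $\ph$ put
\begin{equation}\label{def}
\sigma_\ph(z)=y^se^{\ph(z)},\qquad\gamma=\int_\Pi\sigma_\ph(z)\,\psi_z\,W(dz).
\end{equation}
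By \eqref{g1}, $y^{s+\delta}\lesssim\sigma_\ph\lesssim y^{s-\delta}$. The contributions of the layers have order $s-2\delta$ by Lemma 3.1, so $\gamma\in C^{7/4}$ a.s. Let $\mu_\ph$ be the Gaussian law of $\gamma$. Its covariance form and its Cameron--Martin norm are
\begin{align*}
C_\ph(b)&=\int\sigma_\ph^2\,\la\psi_z,b\ra^2dz,\\
\|a\|_\ph^2&=\min\Big\{\int h^2dz:\ a=\int\sigma_\ph\psi_z\,h\,dz\Big\}=\sup_b\frac{\la a,b\ra^2}{C_\ph(b)} .
\end{align*}

\noindent{\bf Definition 3.1.} {\it On the space $X=H^{3/2}\times H^{-1/4}$ of pairs $\omega=(\gamma,\ph)$ we define the probability measure $\mu(d\gamma,d\ph)=\mu_\ph(d\gamma)\,\nu(d\ph)$.}

\st{Proposition 3.1.} {\it Let $\ph$ be good.\\
i) With constants depending on $\ph$ only through $L$ in \eqref{g1},
\begin{equation}\label{sob}
\|a\|_{H^{s+1/2-\delta}}\lesssim\|a\|_\ph\lesssim\|a\|_{H^{s+1/2+\delta}},\qquad C_\ph(b)\lesssim\|b\|_{H^{-1}}^2 .
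\end{equation}
Trigonometric polynomials are dense in the Cameron--Martin space of $\mu_\ph$.\\
ii) For smooth $b$, the law of $e^b\gamma$ is equivalent to $\mu_{\ph+b}$.\\
iii) For $f\in\Diff$, the field $\tilde\ph=\ph\circ f+s\log f'$ is good, and the law of $\gamma\circ f$ is absolutely continuous with respect to $\mu_{\tilde\ph}$.}

\st{Proof.} i) The covariance is monotone in $\sigma$. For $\sigma=y^r$ it is the multiplier $\int_0^1y^{2r}\hat\psi(py)^2dy$, which is comparable to $(1+|p|)^{-2r-1}$. This gives \eqref{sob}. Compactly supported functions $h$ give a dense set of smooth vectors $a$, and by \eqref{sob} these can be approximated by trigonometric polynomials.

ii) The kernel $e_z=(e^b\sigma_\ph(z)-\sigma_{\ph+b}(z))\psi_z$ satisfies $\|\p^je_z\|_\infty\lesssim y^{s+1-\delta-j}$. Lemma 3.1 and Corollary 3.1 give absolute continuity. For the converse replace $(\ph,b)$ by $(\ph+b,-b)$.

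iii) The map $\jmath(x,y)=(f(x),f'(x)y)$ preserves $dz$. Choose $n_0$ so that $\jmath$ maps $\Pi'=\bigcup_{n\ge n_0}\Pi_n$ into $\Pi$. Let $\tilde W$ be the pullback of $W$ by $\jmath$ on $\Pi'$, completed by independent white noise on $\Pi\setminus\Pi'$. Then
\[
\gamma\circ f=r+\int_{\Pi'}\sigma_\ph(\jmath z)\,(\psi_{\jmath z}\circ f)\,\tilde W(dz).
\]
Here $r$ is smooth and independent of $\tilde W$. We use the filtration generated by $r$ and the layers of $\tilde W$, with $r$ included in $\F_0$. Since
\[
\psi_{\jmath z}(f(t))=\psi\Big(\frac{f(t)-f(x)}{f'(x)y}\Big),
\]
Taylor's formula gives $\|\p^j(\psi_{\jmath z}\circ f-\psi_z)\|_\infty\lesssim y^{1-j}$. The field $\ph\circ f$ satisfies \eqref{g2} by a change of variables. Therefore
\[
\ph(\jmath z)=y^{-1}\Big\la\ph\circ f,\frac{f'}{f'(x)}\,\psi_{\jmath z}\circ f\Big\ra=(\ph\circ f)(z)+O(y^{1-\delta}).
\]
It follows that $\tilde\ph$ is good and that $\sigma_\ph(\jmath z)=\sigma_{\tilde\ph}(z)(1+O(y^{1-\delta}))$. By Lemma 3.1, $\gamma\circ f$ differs from $\int\sigma_{\tilde\ph}\psi_z\,\tilde W(dz)$ by the sum of an adapted sequence of order $s+1-3\delta$. The smooth term $r$ and the first $n_0$ layers do not affect this order. Now apply Corollary 3.1.\qed

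\st{3.3. Quasi-invariance.} Let $F(t,\theta)$ be a smooth real function on $\T\times\R$ with $F_\theta>0$. We write $F(\gamma)$ for $t\mapsto F(t,\gamma(t))$, and $\ell_F(\gamma)=\log F_\theta(\gamma)$. Such functions and the diffeomorphisms $f\in\Diff$ act continuously on $X$ by
\begin{align}
F\cdot(\gamma,\ph)&=\big(F(\gamma),\ \ph+\ell_F(\gamma)\big),\label{actF}\\
f\cdot(\gamma,\ph)&=\big(\gamma\circ f^{-1},\ (\ph-s\log f')\circ f^{-1}\big).\label{actf}
\end{align}
By the chain rule these formulas respect composition.

\st{Theorem 3.1.} {\it i) The measure $\mu$ is quasi-invariant under $\Diff$.\\
ii) For every $F$ as above, $F_*\mu$ is absolutely continuous with respect to $\mu$.\\
iii) The loop $ax+b$ group, consisting of the maps $F=e^{\alpha(t)}\theta+b(t)$ with $\alpha$ and $b$ smooth, acts ergodically on $(X,\mu)$.}

\st{Proof.} i) The law of $\tilde\ph$ in Proposition 3.1 iii) is equivalent to $\nu$, by Proposition 2.2 i) and the Cameron--Martin theorem. Hence $(f^{-1})_*\mu\ll\mu$ for every $f$, which proves the claim.

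ii) The shift $\ell_F(\gamma)$ depends on all layers of the noise, while $\ph$ enters \eqref{def} from the first layer on. We therefore begin with another description of the measure class, in which a part of $\ph$ is revealed gradually.

{\it Step 1.} Let $\ph^0$ have law $\nu$, and let $W$ and $W'$ be white noises, all three independent. Let $\F_n$ be generated by $\ph^0$ and by both noises on the layers $\Pi_i$ with $i<n$. Define
\begin{equation}\label{recipe}
\begin{gathered}
m_n=\sum_{i<n}\int_{\Pi_i}y\,\psi_z\,W'(dz),\qquad m=\lim m_n,\qquad\ph=\ph^0+m,\\
\sigma(z)=\sigma_{\ph^0}(z)\,e^{m_n(x)}\quad(z\in\Pi_n),\qquad\gamma=\int\sigma\psi_z\,W(dz).
\end{gathered}
\end{equation}
Note that $\sigma$ is predictable. We claim that the law $\mu^\sharp$ of $(\gamma,\ph)$ is equivalent to $\mu$.

The increments of $m_n$ have order $1-\delta$. So $m\in H^{1/2}$, and the law of $\ph$ is equivalent to $\nu$. Moreover, $m(z)-m_n(x)=O(y^{1-\delta})$ on $\Pi_n$, which gives $\sigma=\sigma_\ph(1+O(y^{1-\delta}))$. Condition on $(\ph^0,W')$, and apply Lemma 3.1 and Corollary 3.1 in both directions. The conditional law of $\gamma$ is then equivalent to $\mu_\ph$, and the claim follows.

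{\it Step 2.} Put $\Delta_n=\int_{\Pi_n}\sigma\psi_z\,W(dz)$ and $\gamma_n=\sum_{i<n}\Delta_i$. The sequence $\Delta_n$ has order $s-2\delta>1$. So the functions $\gamma_n$ are uniformly bounded, and $\|\p^j\gamma_n\|_\infty\lesssim2^{n(j-1)}$ for $j\ge1$. By the chain rule, for any smooth $K(t,\theta)$,
\begin{equation}\label{chain}
\|\p^jK(\gamma_n+u\Delta_n)\|_\infty\lesssim2^{n(j-1)}\qquad(j\ge1,\ 0\le u\le1).
\end{equation}
Taylor's formula with integral remainder now shows that
\begin{equation}\label{taylor}
\begin{aligned}
&K(\gamma_{n+1})-K(\gamma_n)&&\text{has order }s-2\delta\ge7/4,\\
&K(\gamma_{n+1})-K(\gamma_n)-K_\theta(\gamma_n)\Delta_n&&\text{has order }2s-4\delta\ge s+3/4 .
\end{aligned}
\end{equation}

{\it Step 3.} By \eqref{taylor} with $K=\log F_\theta$, the function $\ell_F(\gamma)$ is the sum of an adapted sequence of order $7/4$. Apply Lemma 3.2 with $a=1$ and with amplitude $y$. We obtain a predictable $h'$ of finite square integral with the following property. If $\tilde m_n$, $\tilde m$ and $\tilde\sigma$ are defined by \eqref{recipe} from $W'+h'$, then
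\[
\tilde m=m+\ell_F(\gamma),\qquad\|\tilde m_n-m_n-\ell_F(\gamma_n)\|_\infty\lesssim2^{-n}.
\]
For $z\in\Pi_n$ we have $\tilde\sigma(z)=\sigma(z)e^{(\tilde m_n-m_n)(x)}$. Together with \eqref{chain}, this shows that the predictable kernel
\[
e_z(t)=\big(F_\theta(t,\gamma_n(t))\,\sigma(z)-\tilde\sigma(z)\big)\,\psi_z(t)
\]
satisfies $\|\p^je_z\|_\infty\lesssim y^{s+1-\delta-j}$. By Lemma 3.1 and the second line of \eqref{taylor},
\[
F(\gamma_{n+1})-F(\gamma_n)=\int_{\Pi_n}\tilde\sigma\psi_z\,W(dz)+r_n,
\]
where $r_n$ is adapted of order $s+3/4$. Include the smooth function $F(\gamma_0)$ in $r_0$, and apply Lemma 3.2 with $a=s$ and with amplitude $\tilde\sigma$. We obtain a predictable $h$ of finite square integral such that
\[
F(\gamma)=\int\tilde\sigma\psi_z\,\big(W(dz)+h\,dz\big).
\]
Thus $F\cdot(\gamma,\ph)$ is the result of applying \eqref{recipe} to $(\ph^0,W+h,W'+h')$. Proposition 2.1 gives $F_*\mu^\sharp\ll\mu^\sharp$.

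iii) Consider a bounded invariant function. For a.e.\ $\ph$ it is invariant under the shifts of $\gamma$ by all trigonometric polynomials with rational coefficients. By Proposition 3.1 i) it depends only on $\ph$. It is then invariant under $\ph\mapsto\ph+\alpha$ for all smooth $\alpha$, so it is constant.\qed

\section{Unitary representations of the loop and Virasoro groups}
{\bf 4.1. The central extension.} We realize $G$ as the group of diffeomorphisms of $\R$ generated by the vector fields $Y(\theta)\p_\theta$, where $Y$ lies in the span of $1$, $\cos\theta$ and $\sin\theta$. The center is generated by $\theta\mapsto\theta+2\pi$. The quotient $\R/2\pi\mathbb{Z}$ is the projective line, with affine coordinate $2\tan(\theta/2)$. The Killing form is
\[
\kappa(Y,Z)=2(Y_\theta Z_\theta-YZ_{\theta\theta}-Y_{\theta\theta}Z-YZ),
\]
an expression independent of $\theta$.

A loop $g\in LG$ is a function $g(t,\theta)$, and it acts on $X$ by \eqref{actF}. By Theorem 3.1 ii), applied to $g$ and $g^{-1}$, it preserves the class of $\mu$. Put
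\[
v[g]=g_t/g_\theta,\qquad u[g]=g_{\theta\theta}/g_\theta,\qquad\Sigma[g]=2v[g]_{\theta\theta}+v[g]+v[g]_\theta\,u[g].
\]
The vanishing of the Schwarzian derivative in the affine coordinate reads
\begin{equation}\label{schw}
2u[g]_\theta=u[g]^2-g_\theta^2+1 .
\end{equation}
For $\ell\in H^{3/2}$ write $\int\ell\,d\ph=-\la\ph,\p\ell\ra$. We define the phase
\begin{equation}\label{phase}
\Psi_g(\gamma,\ph)=\int\ell_g(\gamma)\,d\ph+\int_\T\int_0^{\gamma(t)}\Sigma[g](t,\theta)\,d\theta\,dt .
\end{equation}
The first term has the form of the phase in \cite{z1}. The second is a term of Wess--Zumino type.

\st{Proposition 4.1.} {\it i) The number $c(g,h)=\Psi_g(h\omega)+\Psi_h(\omega)-\Psi_{gh}(\omega)$ does not depend on $\omega\in X$. It is a smooth $2$-cocycle on $LG$, and the associated Lie algebra cocycle is $\int_\T\kappa(Y,\p Z)\,dt$.\\
ii) $\Psi_g(\gamma+2\pi,\ph)=\Psi_g(\gamma,\ph)$.}

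\st{Proof.} i) In this proof $\circ h$ means the substitution $\theta\mapsto h(t,\theta)$. Put
\[
\ell_1=\log g_\theta\circ h,\quad\ell_2=\log h_\theta,\quad u_i=\p_\theta\ell_i,\quad v=v[h],\quad w=(v[g]\circ h)/h_\theta .
\]
The chain rule and \eqref{schw} for $h$ give
\begin{gather*}
v[gh]=w+v,\qquad u[gh]=u_1+u_2,\qquad v[g]_\theta\circ h=w_\theta+wu_2,\\
\big((2v[g]_{\theta\theta}+v[g])\circ h\big)h_\theta=2w_{\theta\theta}+w+2w_\theta u_2+wu_2^2,\\
\p_t\ell_1=w_\theta+w(u_1+u_2)+vu_1,\qquad\p_t\ell_2=v_\theta+vu_2 .
\end{gather*}
Consequently
\begin{equation}\label{pw}
\begin{aligned}
(\Sigma[g]\circ h)h_\theta+\Sigma[h]-\Sigma[gh]&=w_\theta u_2+wu_2^2+wu_1u_2-v_\theta u_1\\
&=u_2\,\p_t\ell_1-u_1\,\p_t\ell_2 .
\end{aligned}
\end{equation}
The first term of \eqref{phase} contributes $\int\ell_1(\gamma)\,d\ell_2(\gamma)$ to $c(g,h)$. This does not involve $\ph$, and its variational derivative in $\gamma$ is $u_1\p_t\ell_2-u_2\p_t\ell_1$. The variational derivative of the contribution of the second term is the left side of \eqref{pw}. The two cancel, so $c(g,h)$ is independent of $\omega$. The cocycle identity follows from the definition.

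Evaluating at $\gamma=0$, we get
\begin{equation}\label{coc}
c(g,h)=\int\ell_1(t,0)\,d\ell_2(t,0)+\int_\T\int_0^{h(t,0)}\Sigma[g]\,d\theta\,dt,
\end{equation}
which is smooth. For $g=\exp Y$ and $h=\exp Z$, the part of \eqref{coc} that is bilinear in $Y,Z$ is
\[
\int_\T\big(Y_\theta\,\p Z_\theta+(2\p Y_{\theta\theta}+\p Y)Z\big)\big|_{\theta=0}\,dt .
\]
Subtracting the same expression with $Y$ and $Z$ exchanged, and integrating by parts, gives $\int\kappa(Y,\p Z)\,dt$.

ii) The difference of the two sides is $N(g)=\int_\T\int_0^{2\pi}\Sigma[g]\,d\theta\,dt$. Comparing i) at $\gamma$ and at $\gamma+2\pi$ shows that $N$ is a homomorphism. Its differential is $\iint(2\p Y_{\theta\theta}+\p Y)\,d\theta\,dt=0$. Since $LG$ is connected and generated by exponentials, $N=0$.\qed

The group $LG$ is contractible, so a central extension of it is determined by its Lie algebra cocycle. Thus $LG\times U(1)$ with the multiplier $e^{ikc}$ is the Kac--Moody extension, and every real level arises in this way.

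\st{4.2. The representations.} Let $\bar X$ be the quotient of $X$ by $\gamma\mapsto\gamma+2\pi$, and let $\bar\mu$ be the image of $\mu$. The first component of a point of $\bar X$ is a contractible loop in the projective line. Both $LG$ and $\Diff$ act on $\bar X$ and preserve the class of $\bar\mu$.

For such a transformation $\Phi$ and a real Borel function $A$, define a unitary operator $[\Phi,A]$ on $L^2(\bar X,\bar\mu)$ by
\begin{equation}\label{koop}
\big([\Phi,A]\xi\big)(\Phi\omega)=e^{iA(\omega)}\Big(\frac{d\Phi_*\bar\mu}{d\bar\mu}(\Phi\omega)\Big)^{1/2}\xi(\omega).
\end{equation}
Then $[\Phi_1,A_1][\Phi_2,A_2]=[\Phi_1\Phi_2,A_1\circ\Phi_2+A_2]$. Let $E_\Phi(\omega)$ be the amount by which $\Phi$ changes the mean value of $\gamma$. This function is well defined on $\bar X$, and $E_{\Phi_1\Phi_2}=E_{\Phi_1}\circ\Phi_2+E_{\Phi_2}$. For $k,\epsilon\in\R$ we set
\[
U(g)=\big[g,\ k\Psi_g+\epsilon E_g\big],\qquad V(f)=\Big[f,\ ks\int\log f'\,d\ph+\epsilon E_f\Big].
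\]
When the parameters matter we write $U_{k,s,\epsilon}$.

\st{Theorem 4.1.} {\it The maps $U$ and $V$ are strongly continuous and satisfy \eqref{r1}, \eqref{r2} and \eqref{r3}.}

\st{Proof.} The terms $E_\Phi$ agree on the two sides of each relation, so we may take $\epsilon=0$. Relation \eqref{r1} is Proposition 4.1.

Put $\chi=\log f'$ and $\ell=\ell_g(\gamma)$. The transformations $fg$ and $(g\circ f^{-1})f$ of $X$ coincide. The phase of $V(f)U(g)$ is $k$ times
\[
\Psi_g+s\int\chi\,d(\ph+\ell).
\]
The second term of \eqref{phase} is invariant under reparametrization, because $\Sigma[g]\,dt$ is a $1$-form in $t$. Hence the phase of $U(g\circ f^{-1})V(f)$ is $k$ times
\[
\Psi_g-s\int\ell\,d\chi+s\int\chi\,d\ph .
\]
The two phases are equal by integration by parts. This proves \eqref{r2}.

With $\chi_i=\log f_i'$, the phase of $V(f_1)V(f_2)$ is $k$ times
\[
s\int(\chi_1\circ f_2)\,d(\ph-s\chi_2)+s\int\chi_2\,d\ph=s\int\log(f_1\circ f_2)'\,d\ph-s^2B(f_1,f_2).
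\]
This proves \eqref{r3}.

The densities in \eqref{koop} can be chosen jointly Borel in $(\Phi,\omega)$, as limits of ratios over a refining sequence of finite partitions. So $U$ and $V$ define Borel homomorphisms from the two centrally extended groups to the unitary group. All these groups are Polish, and a Borel homomorphism of Polish groups is continuous \cite[Theorem 9.10]{kech}.\qed

\noindent{\bf Remark.} In the usual normalizations the level has absolute value $|K|=8\pi|k|$. The Virasoro central charge in \eqref{r3} then has absolute value $6s^2|K|$.

\section{Irreducibility and inequivalence}
{\bf 5.1. The cost of a small translation.} We will recover $\ph$ from the Cameron--Martin norms of small bumps. For $z=(x,y)$ with $y\le1/2$, let $\vartheta_z(z')$ equal $\mathrm{sign}(x'-x)$ on the box $\{|x'-x|<y,\ y/2<y'<y\}$ and zero elsewhere. Put
\[
a_z=\int\vartheta_z(z')\,\psi_{z'}\,dz' .
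\]
Then $a_z(t)=a_*((t-x)/y)$, where $a_*$ is a fixed nonzero odd smooth function supported in $[-2,2]$. In particular $a_z$ has mean zero. By \eqref{sob},
\begin{equation}\label{size}
\|a_z\|_\ph\gtrsim y^{-s+\delta},\qquad C_\ph(\p a_z)\lesssim y .
\end{equation}
Define $\zeta_z(\ph)$ by
\begin{equation}\label{zeta}
\log\|a_z\|_\ph=-s\log y-\ph(z)+\zeta_z(\ph).
\end{equation}

\noindent{\bf Lemma 5.1.} {\it The family $\zeta_z$ is bounded in $L^p(\nu)$ for every $p<\infty$. For each fixed $x$, $\zeta_z-\E\zeta_z\to0$ weakly in $L^2(\nu)$ as $y\to0$.}

\st{Proof.} The definition of $a_z$ gives $\|a_z\|_\ph^2\le\int\vartheta_z^2\sigma_\ph^{-2}dz'$. By \eqref{g3}, $\E e^{2\zeta_z}$ is bounded.

For the opposite bound take an integer $q>s$ and put $b_z=y^{2q-1}\p^{2q}a_z$. Then $\la a_z,b_z\ra$ is a nonzero constant, so $\|a_z\|_\ph^{-2}\lesssim C_\ph(b_z)$ with a nonrandom constant. The pairing $\la\psi_{z'},b_z\ra$ vanishes unless $|x'-x|\le2y+y'$. It is $O(y'/y)$ for $y'\le y$. By integration by parts it is $O((y/y')^{2q})$ for $y'\ge y$. Writing $r=y'/y$ and using \eqref{g3}, we obtain
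\[
\E e^{-2\zeta_z}\lesssim\int_0^1r^{2s}\,\frac{dr}r+\int_1^\infty r^{2s+1-4q}\,\frac{dr}r<\infty .
\]
This proves the first assertion.

Now fix a good $\ph$ and a smooth $b$. By Proposition 3.1 ii) and the Feldman--H\'ajek theorem, $\|e^ba\|_{\ph+b}^2-\|a\|_\ph^2$ is the form of a compact operator on the Cameron--Martin space of $\mu_\ph$. The unit vectors $a_z/\|a_z\|_\ph$ tend weakly to zero in this space. Indeed, the functionals $\la\cdot,b_1\ra$ with $b_1$ smooth are dense in its dual, and they tend to zero on these vectors by \eqref{size}. Hence
\[
\|e^ba_z\|_{\ph+b}\big/\|a_z\|_\ph\to1 .
\]
By \eqref{sob} and \eqref{size},
\[
\|(e^b-e^{b(x)})a_z\|_{\ph+b}\lesssim y^{1-s-\delta}=o(\|a_z\|_\ph).
\]
So $\|a_z\|_{\ph+b}/\|a_z\|_\ph\to e^{-b(x)}$, which means that $\zeta_z(\ph+b)-\zeta_z(\ph)\to0$.

This difference is bounded in $L^2(\nu)$, by the first assertion and the Cameron--Martin formula. Its expectation therefore tends to zero. In other words, the inner product of $\zeta_z-\E\zeta_z$ with the Cameron--Martin density of $b$ tends to zero. These densities span a dense subspace.\qed

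\st{5.2. The field belongs to the algebra of the loop group.} For a smooth function $a$ of mean zero, let $U(a)$ be the operator of the loop $g(t,\theta)=\theta+a(t)$. For this loop $\ell_g=0$, $E_g=0$ and $\Psi_g=\la\gamma,\p a\ra$.

\st{Proposition 5.1.} {\it The von Neumann algebra generated by the operators $U(a)$ contains multiplication by $e^{i\la\ph,\chi\ra}$ for every smooth $\chi$.}

\st{Proof.} Formula \eqref{koop} defines $U(a)$ on $L^2(X,\mu)$ as well. The set of $\omega$ for which the mean of $\gamma$ lies in $[0,2\pi)$ is invariant under these translations, and it is a fundamental domain for $\bar X$. Multiplication by the square root of a density identifies its $L^2$ space with $L^2(\bar X,\bar\mu)$. This identification respects the operators $U(a)$ and multiplication operators. So it suffices to work on
\[
L^2(X,\mu)=\int^\oplus L^2(\mu_\ph)\,\nu(d\ph).
\]

Since $\la a,\p a\ra=0$, we have $U(\tau a)=e^{i\tau P(a)}$, where $P(a)$ is self-adjoint and acts in each fibre. For smooth $b$ let $\xi_b=e^{i\la\gamma,b\ra}$. The Cameron--Martin formula and a Gaussian integral give, in the fibre over $\ph$,
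\begin{equation}\label{weyl}
\begin{aligned}
(\xi_{b_1},U(\tau a)\xi_{b_2})=\exp\Big(&-\frac{\tau^2}8\|a\|_\ph^2-\frac12C_\ph(\tau k\,\p a+b_2-b_1)\\
&-\frac{i\tau}2\la a,b_1+b_2\ra\Big).
\end{aligned}
\end{equation}
Let $\mathcal D$ be the span of the vectors $u(\ph)\xi_b$, where $u$ is bounded and supported on good fields that satisfy \eqref{g1} with a common $L$. This space is dense. The constants in \eqref{size} are uniform on the support of each such $u$.

Put $Q_z=2P(a_z)/\|a_z\|_\ph$. By \eqref{weyl} and \eqref{size}, for $\xi,\eta\in\mathcal D$,
\[
(\xi,e^{i\tau Q_z}\eta)\to e^{-\tau^2/2}(\xi,\eta)\qquad(y\to0).
\]
In the state $\xi_b$ of each fibre, $Q_z$ has a Gaussian distribution. Its mean tends to $0$ and its variance to $1$, uniformly in $x$ and on the support of $u$. Hence $\mathcal D$ lies in the domain of $\log|Q_z|$, and the vectors $\log|Q_z|\,\eta$ are bounded for each $\eta\in\mathcal D$. This bound gives uniform integrability of the logarithm with respect to the spectral measures. It follows that
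\[
\log|Q_z|\,\eta\to c_0\eta\quad\text{weakly},
\]
where $c_0$ is the mean of $\log|\mathsf n|$ for a standard real Gaussian variable $\mathsf n$.

By \eqref{zeta},
\[
\log|P(a_z)|=\log|Q_z|+\zeta_z-\ph(z)-s\log y-\log2 .
\]
Define on $\mathcal D$
\[
O_y=\int_\T\chi(x)\Big(\log|P(a_{(x,y)})|-\E\zeta_{(x,y)}+s\log y+\log2-c_0\Big)dx .
\]
We have $\int\chi(x)\ph(x,y)\,dx\to\la\ph,\chi\ra$ in $L^2(\nu)$. Lemma 5.1 and dominated convergence in $x$ now give
\[
O_y\eta\to-\la\ph,\chi\ra\,\eta\quad\text{weakly, for every }\eta\in\mathcal D .
\]

Let $T$ be a bounded operator commuting with all $U(a)$. It commutes with the spectral projections of each $P(a_z)$, so $(O_y\xi,T\eta)=(T^*\xi,O_y\eta)$ for $\xi,\eta\in\mathcal D$. Passing to the limit, we get the same identity for multiplication by $\la\ph,\chi\ra$. The space $\mathcal D$ is a core for this operator, since it is dense, lies in the domain and is invariant under $e^{i\tau\la\ph,\chi\ra}$. Thus $T$ commutes with $e^{i\la\ph,\chi\ra}$.\qed

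\st{5.3. The main theorem.}

\st{Theorem 5.1.} {\it Let $k\in\R$, $s\ge2$ and $\epsilon\in\R$.\\
i) The representation $U_{k,s,\epsilon}$ of the centrally extended loop group is irreducible.\\
ii) The operator $V(f)$ is, up to a scalar, the only unitary operator satisfying \eqref{r2}.\\
iii) If $U_{k,s,\epsilon}$ and $U_{k,s',\epsilon'}$ are equivalent, then $s=s'$ and $\epsilon-\epsilon'\in\mathbb{Z}$.}

\st{Proof.} i) Let $T$ commute with $U(LG)$. By Proposition 5.1 it commutes with $e^{i\la\ph,\chi\ra}$. It therefore commutes with
\[
e^{-i\la\ph,\chi\ra}\,U(g)^{-1}e^{i\la\ph,\chi\ra}U(g)=e^{i\la\ell_g(\gamma),\chi\ra}.
\]
Take the constant loop $g=\exp(\tau Y)$, replace $\chi$ by $\chi/\tau$ and let $\tau\to0$. We find that $T$ commutes with $e^{i\la\cos\gamma,\chi\ra}$ and $e^{i\la\sin\gamma,\chi\ra}$. Countably many of the functions obtained so far separate the points of $\bar X$. So they generate $L^\infty(\bar X,\bar\mu)$, which is maximal abelian. Hence $T$ is multiplication by an $LG$-invariant function, which we also denote by $T$.

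To see that this function is constant, we pass to the affine coordinate. Let $F(\theta)=2\arctan(\theta/2)$, and let $\iota:X\to\bar X$ be the map induced by \eqref{actF}. Its image $\mathcal O$ consists of the pairs whose loop avoids the point $\pi$. By Theorem 3.1 ii), $\iota_*\mu\ll\bar\mu$. Conversely, the restriction of $F^{-1}$ to any compact subinterval of $(-\pi,\pi)$ extends to a smooth function on $\R$ with positive derivative. Theorem 3.1 ii) for these extensions gives $\bar\mu|_{\mathcal O}\ll\iota_*\mu$.

The map $\iota$ intertwines the loop $ax+b$ group with a subgroup of $LG$. By Theorem 3.1 iii), $T\circ\iota$ is constant a.e., so $T$ is constant a.e.\ on $\mathcal O$. The translates of $\mathcal O$ by trigonometric polynomials with rational coefficients form a countable cover of $\bar X$. Since $T$ is invariant, it is constant.

ii) This follows from i) and Schur's lemma.

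iii) The constant loop $\theta\mapsto\theta+2\pi$ acts by $e^{2\pi i\epsilon}$, which determines $\epsilon$ modulo $\mathbb{Z}$. Next fix $x$. The variance of $\ph(z)$ is $O(\log(1/y))$. By \eqref{zeta} and Lemma 5.1, $\log\|a_z\|_\ph/\log(1/y)\to s$ in probability. Formula \eqref{weyl} now shows that, as $y\to0$, the operators $U(y^ra_z)$ tend weakly to $1$ for $r>s$ and to $0$ for $r<s$. So $s$ is determined by the representation.\qed

\section{Open questions}
{\bf 6.1. Local algebras and fusion.} By \eqref{coc}, the cocycle $c$ vanishes on loops with disjoint supports. Let $\mathcal M(I)$ be the von Neumann algebra generated by the loops supported in an interval $I$. The algebras of disjoint intervals commute, and $V(f)$ carries $\mathcal M(I)$ onto $\mathcal M(f(I))$. We have not proved that $V(f)\in\mathcal M(I)$ when $f$ is supported in $I$, nor found a formula for the stress tensor in terms of the currents. We have also not constructed a fusion product, so the tensor category conjectures of \cite{z1,fz} are not settled here. Theorems 4.1 and 5.1 provide irreducible unitary objects with the coordinate covariance that such a construction would use. We do not know whether they are related to the renormalized modules of \cite{fz}.

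\st{6.2. Other exponents and other groups.} The condition $s\ge2$ was chosen to keep the estimates simple. It would be interesting to find all pairs consisting of a level and a Virasoro central charge that occur in irreducible unitary representations. For a split group of higher rank it is natural to let $\ph$ take values in a Cartan subalgebra, and to replace \eqref{def} by an ordered product in the unipotent group that parametrizes the big cell. Commutators of bumps then have the same size as the bumps attached to nonsimple roots, and Lemma 3.2 would have to be extended accordingly.

\end{document}
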